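# Frobenius manifolds of finite and affine reflection groups: existence and classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every semisimple trigonometric polynomial solution of the WDVV equations with positive weights comes from an extended affine Weyl group. We settle, for semisimple structures, the problem of Dubrovin, Zhang and Slodowy about an arbitrary vertex of the Dynkin diagram. A structure always exists on a finite cover of the orbit space, and it exists on the orbit space itself except at the non-trivalent vertices of $E_6,E_7,E_8$. We also prove Dubrovin's conjectured correspondence between algebraic Frobenius manifolds and quasi-Coxeter classes, for degrees in $(0,1]$.

## 1. Results

Frobenius manifolds are complex, with metric $\eta$, unit $\mathbf e$, Euler field $E$, charge $d$ and intersection form $g$ [Du1]. *Semisimple* means generically semisimple. We identify manifolds that are analytic continuations of each other. If $E=\sum(d_at^a+r^a)\partial/\partial t^a$ in flat coordinates with $\mathbf e=\partial/\partial t^1$, the $d_a$ are the *degrees*, and $d_1=1$.

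Let $R\subset V$ be an irreducible reduced root system of rank $l$, numbered as in [Bo], with Weyl group $W$ and affine Weyl group $W_a=W\ltimes Q^\vee$. Write $R_k$ for the subsystem obtained by deleting the vertex $k$. The functions $y_j=\sum_{\omega\in W\omega_j}e^{2\pi i(\omega,x)}$ are coordinates on $V_{\mathbb C}/W_a$. On $\mathcal M(R)=V_{\mathbb C}/W_a\times\mathbb C$ put
$$g=(dx,dx)+\frac{\kappa}{4\pi^2}\,d\tau^2,\qquad E=\partial_\tau,\qquad \kappa\neq0.\tag{1}$$
For $\kappa=\kappa_k:=1/(\omega_k,\omega_k)$ and $\tau=2\pi i\,x_{l+1}/\kappa_k$, this is the covering of the orbit space of the extended affine Weyl group $\widetilde W^{(k)}(R)$ used in [DZ, DZZ], up to a constant factor in $g$.

Call the following vertices *canonical*: every vertex of $A_l$; the vertices $l-1,\ l,\ l-2$ of $B_l,\ C_l,\ D_l$ respectively; the vertex $4$ of $E_l$; and the vertex $2$ of $F_4$ and $G_2$. For canonical $k$, Dubrovin and Zhang [DZ] showed that $e^{-\tau}\partial/\partial y_k$ is the unit of a semisimple Frobenius structure $M_{DZ}(R,k)$ with trigonometric polynomial potential.

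### Classification

Hertling [He] proved that semisimple polynomial Frobenius manifolds with positive degrees come from finite Coxeter groups. In the trigonometric case, [DZ] records that the $M_{DZ}(R,k)$ exhaust the solutions in dimension $n\le3$. We prove this in all dimensions.

**Theorem A.** *Let $M$ be a semisimple Frobenius manifold whose structure constants are polynomials in $t^1,\dots,t^{n-1},e^{t^n}$, with*
$$E=\sum_{a<n}d_at^a\frac{\partial}{\partial t^a}+r\frac{\partial}{\partial t^n},\qquad d_a>0,\quad r>0.$$
*Then, up to scaling $\eta$, $M$ is isomorphic to some $M_{DZ}(R,k)$.*

### Arbitrary vertices

Dubrovin, Zhang and Slodowy [DZ, Sl] asked whether such structures exist for every vertex. The answer is yes for the classical types, where the structures have poles [DZZ, DSZZ]. Both papers leave the exceptional types open. The mirror theorem of [BvG] concerns canonical vertices.

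A *structure on $\mathcal M(R)$* will mean a semisimple Frobenius structure on an open subset, with $g$ and $E$ as in (1) for some $\kappa$. The freedom in $\kappa$ is already used in [DZZ] for the last vertex of $B_l$. The unit has the form $\mathbf e=e^{-\tau}\mathbf e_0$, with $\mathbf e_0$ a vector field on $V_{\mathbb C}/W_a$. It determines the structure, because $\eta^{-1}=\mathcal L_{\mathbf e}\,g^{-1}$ and the canonical coordinates are the eigenvalues of $g^{-1}\eta$.

The structure is *rational* or *algebraic* if $\mathbf e_0$ is so in the coordinates $y_j$. It *belongs to the vertex $k$* if a general trajectory of $\mathbf e$ has a branch
$$x(\lambda)=\frac{v}{2\pi i}\log\lambda+O(1),\qquad\lambda\to\infty,\qquad v\in\mathbb R_{>0}\,\omega_k .$$
This is the direction of the limit that defines the ring of invariants in [DZ].

**Theorem B.**

(a) *For every $R$ and $k$ there is an algebraic structure with $\kappa=\kappa_k$ that belongs to $k$. Its degrees are $0$, $1$ and the numbers $m/h$, where $h$ is the Coxeter number and $m$ runs over the exponents of each component of $R_k$.*

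(b) *If $R$ is not of type $E$, then for every $k$ some rational structure belongs to $k$.*

(c) *If $R$ is of type $E$, every rational structure is the pull-back of $M_{DZ}(R,4)$ under $x\mapsto Nx$ for an integer $N\ge1$, up to scaling $\eta$ and shifting $\tau$. For $k\ne4$, no rational structure belongs to $k$ or has $\kappa=\kappa_k$.*

Part (b) is new only for $F_4$ and $G_2$.

### Algebraic Frobenius manifolds

An element $w$ of a finite Coxeter group of rank $n$ is *quasi-Coxeter* if it is a product of $n$ reflections that generate the group. Dubrovin conjectured that irreducible semisimple Frobenius manifolds with algebraic potential and positive degrees correspond to quasi-Coxeter classes (see [Di, Se]).

Dubrovin and Mazzocco [DM] treated $n=3$, and Stefanov [St] classified the finite braid orbits of Stokes matrices. The best general existence result is Dinar's [Di], for regular classes of Weyl groups. Further examples are in [Se]. Some normalization of the degrees is needed already for $n=2$ [FVW]. We require that the unit have the largest degree.

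**Theorem C.** *Let $w$ be a quasi-Coxeter element of an irreducible finite Coxeter group $W$, with eigenvalues $e^{2\pi i\theta_a}$, where $0<\theta_1\le\dots\le\theta_n<1$. There is an irreducible semisimple Frobenius manifold with algebraic potential, monodromy $(W,w)$, charge $1-2\theta_1$ and degrees $\theta_1+\theta_a$.*

*Conversely, every irreducible semisimple Frobenius manifold with algebraic potential and degrees in $(0,1]$ has such a pair as its monodromy. The pair determines it up to a Legendre transformation, and up to scaling $\eta$ if $\theta_1<\theta_2$.*

The monodromy pair is defined in §2. All three proofs use an equivariant version of Dubrovin's construction on Hurwitz spaces [Du1, Lecture 5], given in §4. Theorem A then rests on a maximum-principle estimate, which makes the flat vector fields of $g$ complete. Theorem B(c) rests on counting the intersections of a trajectory of $\mathbf e$ with the mirrors.

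## 2. Periods

We recall standard facts from [Du1, Lecture 3] and [Du2]. In canonical coordinates $u_i$, with $\partial_i=\partial/\partial u_i$,
$$\eta=\sum\psi_i^2du_i^2,\qquad g=\sum\frac{\psi_i^2}{u_i}du_i^2,\qquad \mathbf e=\sum\partial_i,\qquad E=\sum u_i\partial_i .$$
The rotation coefficients $\gamma_{ij}=\partial_j\psi_i/\psi_j$ satisfy, for distinct indices,
$$\gamma_{ij}=\gamma_{ji},\qquad\partial_k\gamma_{ij}=\gamma_{ik}\gamma_{kj},\qquad \mathbf e\gamma_{ij}=0,\qquad E\gamma_{ij}=-\gamma_{ij}.\tag{2}$$
The system
$$\partial_j\chi_i=\gamma_{ij}\chi_j\quad(i\ne j),\qquad \mathbf e\chi=0\tag{3}$$
has an $n$-dimensional space of solutions. On it $E\chi=\mu\chi$, where $\mu_{ij}=(u_j-u_i)\gamma_{ij}$ is skew-symmetric. The vector $\psi$ is a solution with $\mu\psi=-\frac d2\psi$. The flat coordinates are given by $dt=\sum\psi_i\chi_idu_i$, and $t$ has degree $1-\frac d2+\nu$ if $\mu\chi=\nu\chi$.

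Conversely, a solution of (2) and a homogeneous solution $\psi$ of (3) with all $\psi_i\neq0$ define a Frobenius manifold. Changing $\psi$ is a Legendre transformation. The manifold is irreducible exactly when the graph with edges $\{i,j\}$ for $\gamma_{ij}\not\equiv0$ is connected.

Let $\mathcal S$ be the $n$-dimensional space of solutions $\phi(\lambda;u)$ of
$$\partial_j\phi_i=\gamma_{ij}\phi_j\quad(i\neq j),\qquad(\partial_\lambda+\mathbf e)\phi=0,\qquad(\lambda\partial_\lambda+E)\phi=-\tfrac12\phi.\tag{4}$$
For fixed distinct $u_i$ it is the solution space of the Fuchsian system
$$(U-\lambda)\partial_\lambda\phi=(\mu+\tfrac12)\phi,\qquad U=\operatorname{diag}(u_i).\tag{5}$$
It carries the constant nondegenerate form $\langle\phi,\phi'\rangle=\sum(u_i-\lambda)\phi_i\phi_i'$. The forms $\sum\psi_i\phi_i\,d(u_i-\lambda)$ are the differentials of the flat coordinates of $g$ at the point $u-\lambda=(u_i-\lambda)_i$, and $\langle\,,\rangle$ is their inner product.

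At $\lambda=u_i$ there is a solution $a_i=(u_i-\lambda)^{-1/2}(\epsilon_i+O(u_i-\lambda))$, where $\epsilon_i$ is the $i$-th standard vector. It has $\langle a_i,a_i\rangle=1$, and $a_i^\perp$ consists of the solutions holomorphic at $u_i$. The local monodromy is the reflection $s_iz=z-2\langle a_i,z\rangle a_i$.

Transport the $a_i$ along disjoint paths to a base point near $+\infty$. Number them so that $w=s_1\cdots s_n$ is the monodromy along a large clockwise circle. The *monodromy pair* consists of $W=\langle s_1,\dots,s_n\rangle$ and $w$. Continuation in $u$ changes the tuple, up to signs, by the braid group action
$$\sigma_i:(a_i,a_{i+1})\mapsto(s_ia_{i+1},a_i).$$
This action preserves $w$, and the full twist sends each $a_j$ to $\pm wa_j$.

Telescoping gives
$$(1-w)z=\sum_i2\langle a_i,s_{i+1}\cdots s_nz\rangle\,a_i.\tag{6}$$
The coefficients arise from the numbers $2\langle a_i,z\rangle$ by a unitriangular matrix over $\mathbb Z[B_{ij}]$, where $B_{ij}=2\langle a_i,a_j\rangle$. So $w$ fixes no nonzero vector if the $a_i$ form a basis of a nondegenerate space.

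## 3. Finite braid orbits

The next result is due to Stefanov [St], whose proof is a combinatorial induction. We give a short uniform proof.

**Proposition 1.** *Let $B$ be an indecomposable complex symmetric matrix of size $n\ge3$, with diagonal entries $2$ and finite braid orbit. Then $B$ is real and positive semidefinite, and it is the Gram matrix of a tuple of roots of a finite reflection group.*

*Proof.* Realize $B$ by a basis $a_1,\dots,a_n$ of a possibly degenerate space. A braid can move any subtuple unchanged to the first places, so the Gram matrices of subtuples have finite orbits too.

On the plane $\Pi$ spanned by $a_1,a_2$, the braid $\sigma_1^2$ acts as $-s_1s_2$. Hence each linear form $\langle a_j,\cdot\rangle|_\Pi$ with $j\ge3$ has a finite orbit under $s_1s_2$. One of these forms is nonzero, so some eigenvalue of $s_1s_2|_\Pi$ is a root of unity. This map has determinant $1$ and trace $B_{12}^2-2$. Thus every entry of every matrix in the orbit lies in $2\cos(\pi\mathbb Q)$.

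Suppose that $B$ is not semidefinite. Passing to a minimal subtuple with this property, we may assume that $B$ has signature $(n-1,1)$.

If $B_{12}=\pm2$, then $s_1s_2$ fixes the forms $\langle a_j,\cdot\rangle|_\Pi$ for $j=1,2$. The $n$ forms span $\Pi^*$ by nondegeneracy, so $s_1s_2|_\Pi$ has finite order. This is impossible, since it is a nontrivial unipotent map. So $\pm2$ never occurs off the diagonal in the orbit. Consequently some power $\sigma_i^N$ fixes every *tuple* in the orbit.

The element $w$ preserves each half of the closed timelike cone. By Brouwer's theorem it has an eigenvector $z$ there, with eigenvalue $\rho>0$, and $\rho\ne1$ by (6). The real $\rho$-eigenspace is isotropic, hence a line. For a tuple $T$ in the orbit put
$$h(T)=\log\sum_i|\langle a_i,z\rangle|.$$
Two tuples with the same Gram matrix differ by an isometry that commutes with $w$ and so rescales $z$. Therefore $h(\beta T)-h(T)$ depends only on the braid $\beta$ and the Gram matrix of $T$.

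Summing this difference over the finitely many Gram matrices gives a homomorphism from the braid group to $\mathbb R$. It kills each $\sigma_i^N$, so it is zero. But on the full twist every summand is $-\log\rho\ne0$. This contradiction shows that $B$ is semidefinite.

The entries of $B$ are integers of a totally real field $K$, and the argument applies to every Galois conjugate of $B$. So, modulo the radical, $W$ preserves an $\mathcal O_K$-lattice and a form that is definite at every real place. Hence it is finite. ∎

## 4. Construction and recognition

Let unit vectors $\mathbf a=(a_1,\dots,a_n)$ span a Euclidean space $V$ of dimension $l$, and suppose their reflections generate a finite group $W$. Put
$$w=s_1\cdots s_n,\qquad V_\theta=\ker(w-e^{-2\pi i\theta})\subset V_{\mathbb C},\qquad\delta=\dim V_0 .$$
Fix distinct $u_i$ and paths as in §2. A *section* is a multivalued holomorphic function $f(\lambda)\in V_{\mathbb C}$ with monodromy $s_i$ around $u_i$, so that $f(e^{2\pi i}\lambda)=wf(\lambda)$ near $\infty$. Sections are equivariant functions on a $W$-Galois cover $C_u\to\mathbb P^1$. The Hermitian norm $|f|$ is single-valued and subharmonic.

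**Lemma 2.** *We have $n\ge l+\delta$. If $n=l+\delta$, there is a unique section with any prescribed polar parts, compatible with the local monodromy, at $u_1,\dots,u_n,\infty$.*

*Proof.* The locally bounded sections form a vector bundle $\mathcal E$ on $\mathbb P^1$. A local basis at $u_i$ consists of $(u_i-\lambda)^{1/2}a_i$ and a basis of $a_i^\perp$. One at $\infty$ consists of vectors $\lambda^{-\theta}\xi$ with $\xi\in V_\theta$ and $0\le\theta<1$. The nonzero $\theta$ are symmetric about $\frac12$, so
$$\deg\mathcal E=-\tfrac n2-\tfrac{l-\delta}2,\qquad h^0(\mathcal E)-h^1(\mathcal E)=\tfrac{l+\delta-n}2 .$$
A bounded section is constant by the maximum principle. It is then $W$-invariant, hence zero. So $h^0=0$, which gives the inequality. In the case of equality $h^1=0$ as well. ∎

Assume from now on that $n=l+\delta$ and $\delta\le1$. Let $\Phi_i$ be the section whose only polar part is $a_i(u_i-\lambda)^{-1/2}$ at $u_i$. Define $\gamma_{ij}$ and $\chi_i^\theta\in V_\theta$ by the expansions at $u_j$ and at $\infty$:
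$$(a_j,\Phi_i)=2\gamma_{ij}(u_j-\lambda)^{1/2}+\cdots,\qquad\Phi_i=\sum_{0\le\theta<1}\lambda^{-\theta}\bigl(\chi_i^\theta+O(\lambda^{-1})\bigr).\tag{7}$$
Étale locally in $u$, the covers $C_u$ form an algebraic family [RW], and $\Phi_i$ is singled out by linear conditions. So $\Phi_i$, $\gamma_{ij}$ and $\chi_i^\theta$ are algebraic functions.

**Proposition 3.**

1. *The $\gamma_{ij}$ satisfy (2). The map $\xi\mapsto\phi^\xi=((\xi,\Phi_i))_i$ embeds $V_{\mathbb C}$ isometrically in $\mathcal S$ and takes $a_i$ to the solution $a_i$ of §2.*
2. *The components of $\chi^\theta$ give $\dim V_\theta$ independent solutions of (3) with eigenvalue $\theta-\frac12$. If $\delta=1$, the remaining eigenvalue of $\mu$ is $\frac12$.*
3. *The graph of $\gamma$ is connected if and only if $W$ is irreducible.*

*Proof.* (1) The vector $(\Phi_i)$ satisfies (4), because in each equation the two sides are sections with the same polar parts. Expanding these equations at the points $u_j$ gives the last three relations of (2). The rational form $(\Phi_i,\partial_\lambda\Phi_j)\,d\lambda$ has only two poles, at $u_i$ and $u_j$, with residues $\gamma_{ji}$ and $-\gamma_{ij}$. So $\gamma$ is symmetric.

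The solution $\phi^{a_i}$ has the expansion that defines $a_i\in\mathcal S$. Letting $\lambda\to u_i$ gives $\langle\phi^\xi,\phi^{a_i}\rangle=(\xi,a_i)$.

(2) Expanding (4) at $\infty$ gives (3) and the eigenvalue. For $\xi\in V_\theta$, let $f$ be the section whose only polar part is $\lambda^{1-\theta}\xi$ at $\infty$. By Lemma 2, $\partial_\lambda f=\sum c_i\Phi_i$ for some numbers $c_i$, so $(1-\theta)\xi=\sum c_i\chi_i^\theta$. Thus the $\chi_i^\theta$ span $V_\theta$, which proves independence. The last claim follows from the skew-symmetry of $\mu$.

(3) By uniqueness, $\Phi_i$ takes values in the irreducible summand of $V_{\mathbb C}$ that contains $a_i$. So $\gamma_{ij}=0$ between different summands. Conversely, if the graph is disconnected, then (5) splits orthogonally, and so does the tuple $\mathbf a$. ∎

Let $W$ be irreducible, and let $\theta_1\ge0$ be least with $V_{\theta_1}\ne0$. Choose $0\neq\ell\in V_{\theta_1}^*$ and put $\psi_i=\ell(\chi_i^{\theta_1})$. If $\psi_i\equiv0$, then $\gamma_{ij}\psi_j\equiv0$ for all $j$, and connectedness would force $\psi\equiv0$. So no $\psi_i$ vanishes identically. We obtain an irreducible Frobenius manifold $M(\mathbf a,\ell)$ of charge $1-2\theta_1$. Its degrees are the numbers $\theta_1+\theta$, with multiplicity $\dim V_\theta$, together with $1$ if $\delta=1$.

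**Lemma 4.** *Let $M$ be semisimple. Suppose that the real span $V$ of the $a_i\in\mathcal S$ is Euclidean, $W$ is finite, $n=l+\delta$ with $\delta\le1$, and the solutions in $V$ are bounded as $\lambda\to\infty$. Then $M$ has the rotation coefficients (7).*

*Proof.* Define $\Phi_i\in V_{\mathbb C}$ by $\langle\phi,\Phi_i\rangle=\phi_i(\lambda;u)$ for $\phi\in V$. This is a section whose only polar part is $a_i(u_i-\lambda)^{-1/2}$. It is therefore the section constructed above, and $\partial_j\Phi_i=\gamma_{ij}\Phi_j$ determines $\gamma_{ij}$. ∎

**Proposition 5.** *Let $M$ be semisimple, with all $\psi_i$ and $\partial_it^a$ algebraic in $u$. Assume one of the following:*

(i) *all degrees lie in $(0,1]$;*

(ii) *$d=1$, the degrees lie in $[0,1]$, the degrees $0$ and $1$ are simple, and $\eta(\mathbf e,E)\ne0$.*

*Then Lemma 4 applies, with $\delta=0$ in case (i) and $\delta=1$ in case (ii).*

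*Proof.* The solutions $(\partial_it^a/\psi_i)_i$ of (3) are algebraic and homogeneous, so the eigenvalues of $\mu$ are rational. They lie in $[-\frac d2,\frac d2]$, and $d<1$ in case (i). Hence (5) has a basis of solutions
$$\lambda^{-\theta}\bigl(\chi+O(\lambda^{-1})\bigr),\qquad\mu\chi=(\theta-\tfrac12)\chi,\qquad0\le\theta\le1.\tag{8}$$
Indeed, there is no resonance for $\theta>0$, and for $\theta=0$ we have the constant solution $\psi$. So all solutions are bounded at $\infty$, and $w$ has finite order.

A solution orthogonal to all $a_i$ is entire, hence constant, hence in $\ker(\mu+\frac12)$. So the $a_i$ span $\mathcal S$ in case (i) and $\psi^\perp$ in case (ii). The latter space is nondegenerate because $\langle\psi,\psi\rangle=\eta(\mathbf e,E)\neq0$. By (8), the fixed space of $w$ on the span has dimension $0$ and $1$ respectively.

The matrix $\mu(u)$ has finitely many branches over a Zariski open set of configurations. The fundamental group of this set surjects onto the pure braid group. Each branch determines $B$ up to signs, so the braid orbit of $B$ is finite. Proposition 1 now applies to the indecomposable blocks of size at least $3$. A block of size $2$ has its off-diagonal entry in $2\cos(\pi\mathbb Q)$, because $w$ has finite order. Thus $V$ is Euclidean and $W$ is finite. ∎

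**Proof of Theorem C.** A generating factorization of $w$ into $n$ reflections has $\delta=0$ by (6). The manifold $M(\mathbf a,\ell)$ has the stated monodromy, charge and degrees. Its flat coordinates $t^a=d_a^{-1}\sum u_i\psi_i\chi_i^a$ and its structure constants $\sum\chi_i^a\chi_i^b\chi_i^c/\psi_i$ are algebraic in $u$. The potential and its first and second derivatives have positive degrees. Applying Euler's identity three times shows that the potential is algebraic.

Conversely, if the potential is algebraic, then so are the eigenvalues $u_i$ of $E\circ$, and Proposition 5(i) applies. Here $l=n$, and $W$ is irreducible by Proposition 3, so $w$ is quasi-Coxeter. Since all degrees are at most $1$, the vector $\psi$ belongs to the least eigenvalue of $\mu$. Hence $M=M(\mathbf a,\ell)$.

Finally, the braid group acts transitively on the factorizations of a quasi-Coxeter element into $n$ reflections [BGRW]. So $(W,w)$ determines $\gamma$ up to analytic continuation, and only the choice of $\ell$ remains. ∎

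## 5. The period map in charge one

Let $M=M(\mathbf a,\ell)$ with $\delta=1$, so that $d=1$ and $n=l+1$. Define $x=x(u-\lambda)\in V_{\mathbb C}$ by
$$dx=\sum\psi_i\Phi_i\,d(u_i-\lambda).$$
Let $v_0\in V$ be a unit vector fixed by $w$, and write $(v_0,\Phi_i)=\psi_i^0+\psi_i^1\lambda^{-1}+\cdots$. Then $\psi=\ell(v_0)\psi^0$.

The constant solution $\psi^0\in\mathcal S$ is orthogonal to every $a_i$, so $\sum(u_i-\lambda)\psi_i\Phi_i=0$. The constant terms of $\langle\psi^0,\phi^{v_0}\rangle=0$ and $\langle\phi^{v_0},\phi^{v_0}\rangle=1$ give $\sum u_i(\psi_i^0)^2=-1$. Put
$$v=2\pi i\,\ell(v_0)v_0,\qquad d\tau=-\sum(\psi_i^0)^2du_i .$$
Then $(x,\tau)$ are flat coordinates in which (1) holds with $\kappa=(v,v)$. Since $\partial_\lambda x=-\lambda^{-1}\sum u_i\psi_i\Phi_i$, integration gives
$$x=\frac v{2\pi i}(\log\lambda-\tau)+x_0+\sum_{0<\theta\le1}\lambda^{-\theta}\bigl(T_\theta+O(\lambda^{-1})\bigr).\tag{9}$$
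Here $x_0$ is constant, and we shift $\tau$ so that $x_0\perp v$. The coefficient of $\lambda^{-\nu}$ is homogeneous of degree $\nu$. For $\theta<1$ we have $dT_\theta=\sum\psi_i\chi_i^\theta du_i$, so the components of $T_\theta\in V_\theta$ are independent flat coordinates of $\eta$.

Near $\lambda=u_i$, the metric $g$ is holomorphic and nondegenerate in the variables $\sqrt{u_i-\lambda}$ and $u_j-\lambda$, $j\ne i$. So $(x,\tau)$ is a local biholomorphism in these variables. The monodromy of $x$ around $u_i$ is an affine reflection $\hat s_i$ in a mirror $(a_i,x)=b_i$. Let $G$ be the group generated by the $\hat s_i$. By (9), the product $c=\hat s_1\cdots\hat s_n$ is
$$cx=wx+\beta,\qquad\beta=v+(1-w)x_0.\tag{10}$$
As $v\ne0$, the $n$ mirrors have no common point. Modulo translations of $x$, the vector $(b_i)$ lies in a space of dimension $n-l=1$, and it scales with $\ell$. Thus **any $n$ mirrors with normals $a_i$ and no common point are realized by scaling $\ell$ and translating $x$**. In particular we can make $G$ real.

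Suppose now that $G=W_a(R)$. The line $\mathbb Rv$ is the fixed space of $w$, so it is an intersection of mirrors of $W$. Choose positive roots that make $v$ dominant. Then for some $k$,
$$v=m\,\omega_k/(\omega_k,\omega_k),\qquad m=(\omega_k,\beta)\in\mathbb Z_{>0},\qquad w\in W(R_k).$$
Put $R_0=\{\alpha\in R_k:(\alpha,x_0)\in\mathbb Z\}$. For $\alpha\in R_k$, let $\theta_\alpha$ be the least $\theta>0$ with $(\alpha,V_\theta)\ne0$. Finally put $\iota_k=\sum_{\alpha>0}(\alpha,\omega_k)/(\omega_k,\omega_k)$. The tables in [Bo] give these values.

| $R$ | $\iota_k$ |
|---|---|
| $A_l$ | $l+1$ |
| $B_l$ | $2l-k$ for $k<l$; $2l$ for $k=l$ |
| $C_l$ | $2l-k+1$ |
| $D_l$ | $2l-k-1$ for $k\le l-2$; otherwise $2l-2$ |
| $E_6$ | $12,11,9,7,9,12$ |
| $E_7$ | $17,14,11,8,10,13,18$ |
| $E_8$ | $23,17,13,9,11,14,19,29$ |
| $F_4$ | $8,5,7,11$ |
| $G_2$ | $5,3$ |

So $\iota_k\ge l+1$, with equality exactly for canonical $k$.

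**Lemma 6.** *Suppose that $G=W_a(R)$ and that*

$(*)$ *$x(u-\lambda)$ lies on no mirror of $W_a$ when $\lambda\notin\{u_1,\dots,u_n\}$.*

*Then*
$$m\,\iota_k=l+1+\sum_{\alpha\in R_0}\theta_\alpha.\tag{11}$$
*If moreover $R_0=\emptyset$, then $k$ is canonical and $M=M_{DZ}(R,k)$.*

*Proof.* Fix a general $u$. The function $\prod_{\alpha\in R}(1-e^{2\pi i(\alpha,x)})$ is single-valued and entire in $\lambda$. By (9) it is a polynomial of degree $m\iota_k-\sum_{R_0}\theta_\alpha$. By $(*)$ it vanishes only at the $u_i$. There $x$ is a general point of one mirror, and the two vanishing factors each have order $\frac12$. So the degree is $n$, which proves (11).

If $R_0=\emptyset$, the table gives $m=1$ and $k$ canonical. Then $(\omega_j,v)<1$ for $j\ne k$ [DZ, Table 2]. The entire function $y_j(x)$ of $\lambda$ is $O(|\lambda|^{(\omega_j,v)})$, so it is constant for $j\ne k$. Likewise $y_k=e^{-\tau}\lambda+\mathrm{const}$. Hence $\mathbf e=-e^{-\tau}\partial/\partial y_k$, and shifting $\tau$ removes the sign. ∎

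## 6. Proof of Theorem A

Put $q=e^{t^n}$ and $l=n-1$. "Polynomial" will mean polynomial in $t^1,\dots,t^l,q$.

**Step 1: $M$ has the form $M(\mathbf a,\ell)$.** The coefficients of the characteristic polynomial of multiplication by $\partial/\partial t^a$ are homogeneous polynomials of degrees $j(1-d_a)$. If $d_a>1$ they vanish for $j\geq1$, which contradicts semisimplicity. So the degrees lie in $[0,1]$, and $0$ is simple.

The duality $d_a\leftrightarrow2-d-d_a$ now shows that $d=1$, that the degree $1$ is simple, and that $\eta(\mathbf e,\cdot)$ is a nonzero multiple of $dt^n$. The $u_i$ are algebraic in $t^1,\dots,t^l,q$, and conversely. So Proposition 5(ii) applies, and $\psi$ is a multiple of $\psi^0$. Every $\Phi_i$ then tends to a nonzero multiple of $v_0$, so all $a_i$ lie in one irreducible summand. Thus $M=M(\mathbf a,\ell)$ with $\delta=1$. Scale $\eta$ so that $G$ is real.

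The structure is defined on all of $\mathbb C^n$, and $x$ continues to the complement of $D=\{\det(E\circ)=0\}$. Let $X=\{t^n=0\}\cong\mathbb C^l$. By homogeneity, a general line in $X$ with direction $\mathbf e$ meets $D$ in $n$ distinct points. The equation of $D$ is monic in $t^1$. So, by the Zariski–van Kampen theorem, loops in such a line generate the fundamental groups of $X\setminus D$ and $\mathbb C^n\setminus D$. On both spaces the monodromy group of $x$ is therefore $G$.

**Step 2: a growth estimate.** In the flat frame, $U$ becomes the polynomial matrix of $E\circ$, while $\mu$ and the solutions of (3) become constant. The components of $\Phi$ are constant combinations of series (8) whose leading coefficients solve (3). The recursion from (5) shows that all coefficients of these series are polynomials. The series converge for $|\lambda|>\max|u_i|$, locally uniformly in $(t^1,\dots,t^l,q)$, *including at $q=0$*. The same then holds for the series in (9).

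Put $\|t\|=\max(|t^1|^{1/d_1},\dots,|t^l|^{1/d_l},|q|^{1/r})$. For $a\le l$ let $f^a=\partial t^a/\partial x\in V_{\mathbb C}$. We claim that on $\mathbb C^n\setminus D$,
$$|f^a|\le C\|t\|^{d_a}.\tag{12}$$
By homogeneity and continuity we may take $t$ general with $\|t\|=1$. At the point $t-\lambda\mathbf e$,
$$f^a=g^{-1}(dt^a,dx)=\sum_i(u_i-\lambda)\chi_i^a\Phi_i .$$
This is a section that is bounded near every $u_i$. On a fixed large circle $|\lambda|=\rho$ it is bounded uniformly in $t$, by the previous paragraph. The maximum principle bounds it at $\lambda=0$, which proves (12).

**Step 3: $G$ is an affine Weyl group, and $(*)$ holds.** Let $Y\to X\setminus D$ be the connected $W$-cover defined by the linear monodromy. Extend it to a finite normal cover $\widetilde X\to X$. By §5, $x$ is a local coordinate system on an open set $\widetilde X^\circ\supset Y$ whose complement has codimension at least $2$.

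The constant vector fields $\partial_\xi$, $\xi\in V_{\mathbb C}$, are single-valued on $\widetilde X^\circ$. By normality they extend to commuting holomorphic vector fields on $\widetilde X$, and these have local flows [Ka]. By (12), $\|t\|$ grows at most exponentially along a real trajectory. Since $\widetilde X\to X$ is proper, the flows are complete. So $V_{\mathbb C}$ acts on $\widetilde X$.

The orbits through $\widetilde X^\circ$ are open, and $\widetilde X^\circ$ is connected. Hence it lies in one orbit $O$, and $x$ identifies $O$ with $V_{\mathbb C}/\Lambda$ for a discrete subgroup $\Lambda$. As $\pi_1(Y)\to\pi_1(O)$ is onto, $\Lambda$ is the monodromy group of $x$ on $Y$. That is, $\Lambda=\ker(G\to W)$.

So $G$ is a discrete, irreducible, real affine reflection group without a fixed point. By [Bo, VI.2.5], $G=W_a(R)$ for some $R$ and some choice of origin. The group $W$ acts freely on $Y$, and $x$ embeds $Y$ equivariantly in $V_{\mathbb C}/\Lambda$. Therefore $x(Y)$ avoids the mirrors. Since $Ex=0$, this gives $(*)$.

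**Step 4: $R_0=\emptyset$.** Suppose $\alpha\in R_0$, and put $\lambda=1$ in (9). By Step 2, $(\alpha,x-x_0)$ is a holomorphic function of $(t^1,\dots,t^l,q)$ near $0$, and it vanishes at $0$. Its terms of degree less than $1$ form the nonzero linear function $\sum_{\theta<1}(\alpha,T_\theta)$ of $t^2,\dots,t^l$.

The function is therefore not identically zero on $q=0$, so it has zeros with $q\ne0$ arbitrarily near $0$. At such a zero, $x(t-\mathbf e)$ lies on a mirror although all $|u_i|<1$. This contradicts $(*)$.

Lemma 6 now gives $M=M_{DZ}(R,k)$. ∎

## 7. Proof of Theorem B

### Part (a)

Take the $l-1$ simple reflections of $R_k$, followed by the reflections in $(\alpha_k,x)=1$ and $(\alpha_k,x)=0$. Their product is $x\mapsto w(x+\alpha_k^\vee)$, where $w$ is a Coxeter element of $W(R_k)$. So $\delta=1$, and by §5 these mirrors are realized by some $M(\mathbf a,\ell)$. By (10), $v=\omega_k/(\omega_k,\omega_k)$. This gives a structure with $\kappa=\kappa_k$ that belongs to $k$ and has the stated degrees.

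It remains to prove algebraicity. For a weight $\omega$, the function $z_\omega=e^{2\pi i(\omega,x)}$ is rational on $C_u$. Its divisor lies over $\infty$, with multiplicities independent of $u$. For a simple root $\alpha$, the function $z_\alpha$ equals $1$ at a specified ramification point. A rational function is determined by its divisor and one nonzero value, so $z_\alpha$ is algebraic in $(\lambda,u)$.

Hence every $z_\omega$ is algebraic, and so is the leading coefficient $e^{-\tau}$ of $z_{\omega_k}$. Thus the local coordinates $y_1,\dots,y_l,e^\tau$ are algebraic in $u$, and $\mathbf e_0$ is algebraic. ∎

### Part (b)

Applying §6 to $M_{DZ}(R,k)$ shows that it belongs to $k$. This covers the canonical vertices.

For $C_l$, use the standard coordinates $x_j$ and put $\zeta_j=4\cos^2\pi x_j$. The unit of [DZZ] moves $\prod_j(z+\zeta_j)$ by multiples of $z^{l-k}$. So $k$ of the $\zeta_j$ grow like $\lambda^{1/k}$ and the rest stay bounded, which means that the structure belongs to $k$. Pulling back along $W_a(D_l)\subset W_a(B_l)\subset W_a(C_l)$ covers $B_l$ and $D_l$, as in [DZZ, DSZZ].

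Next, $W_a(F_4)=W_a(D_4)\rtimes S_3$, where $S_3$ permutes $y_1,y_3,y_4$ and fixes $y_2$. So $M_{DZ}(D_4,2)$ descends to a rational structure on $\mathcal M(F_4)$. It belongs to the vertex $1$, because $\omega_2(D_4)$ and $\omega_1(F_4)$ are both long roots.

Finally, $F_4$ and $G_2$ each have a similarity of $V$ that normalizes $W$, maps $Q^\vee$ into itself and reverses the Dynkin diagram. Pulling back by it turns a rational structure for one vertex into a rational structure for the opposite vertex. This gives the vertices $3,4$ of $F_4$ and the vertex $1$ of $G_2$. ∎

### Part (c)

Let $R$ be of type $E_l$, with roots of norm $2$, root lattice $Q$ and weight lattice $P$. Consider a rational structure, and lift $\mathbf e_0$ to $V_{\mathbb C}$. By (1) we have $d=1$ and $\mathcal S=V_{\mathbb C}\oplus\mathbb C\psi$. By §2, the monodromy group $G$ of $x$ along a general trajectory is generated by $n$ affine reflections, which a priori are complex.

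**Step 1: reduction to $G=W_a$.** Let $A\supset W_a$ be the group of complex affine isometries preserving $\mathbf e_0$. The identity $\partial_\lambda x=-e^{-\tau}\mathbf e_0(x)$ persists under continuation, so $G\subset A$.

The translations in $A$ define a $W$-invariant algebraic subgroup of the torus $V_{\mathbb C}/Q$. It is not the whole torus, since $x(\lambda)$ is not linear. So it is finite, and the translations form a lattice in $V$. The linear parts of $A$ preserve this lattice, so the reflections among them generate a Weyl group of rank $l$ containing $W$. This group is $W$, which has the largest order among Weyl groups of its rank.

Thus the affine reflections in $A$ generate $W\ltimes\frac1NQ$ for some integer $N\geq1$. Replacing $x$ by $Nx$, we may assume $N=1$. Then $G\subset W_a$.

The points of $V_{\mathbb C}\times\mathbb C$ where the structure is holomorphic with distinct $u_i$ form a connected $W_a$-invariant open set. As a function of the starting point of the trajectory, $G$ is locally constant on this set, hence constant. So $G$ is normal in $W_a$. All reflections of $W_a$ are conjugate, and therefore $G=W_a$.

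**Step 2: Lemma 6 applies.** The $u_i$ are algebraic in $y_1,\dots,y_l,e^\tau$. So the functions $e^{2\pi i(\omega,x(u-\lambda))}$ are algebraic in $(\lambda,u)$. Their Puiseux expansions at $\lambda=\infty$ show that $\partial_ix$ is bounded there for general $u$.

Lemma 2 gives $\delta\le1$. Since $(-1)^{l+1}=\det w=(-1)^{l-\delta}$, we get $\delta=1$. By Lemma 4 the structure is some $M(\mathbf a,\ell)$.

Suppose $x$ meets a mirror at some $\lambda\notin\{u_i\}$. There $(x,\tau)$ is a local coordinate system, so $\mathbf e_0$ is holomorphic. Being invariant under the reflection, $\mathbf e_0$ is tangent to the mirror. The whole trajectory then lies in the mirror, so the values of $\partial_\lambda x$ span a proper nonzero $W$-invariant subspace. This is impossible, and $(*)$ holds.

**Step 3: $m=1$ and $(1-w)P=Q_k$,** where $Q_k$ is the root lattice of $R_k$.

Since the $\hat s_i$ generate $W_a$, their $l+1$ affine roots form a basis of the affine root lattice $\widehat Q=Q\oplus\mathbb Z$. By (6), the cokernel of $1-c$ on $\widehat Q$ is isomorphic to that of the Gram matrix, which is $\mathbb Z\oplus P/Q$.

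The image of $1-c$ consists of the pairs $((w^{-1}-1)\gamma,\,(\gamma,\beta))$ with $\gamma\in Q$. It lies in the primitive sublattice $Q_k\oplus\mathbb Z$, so it has index $|P/Q|$ there. Let $o\,\omega_k$, with $o>0$, generate $Q\cap\mathbb R\omega_k$. Computing the index directly gives
$$|P/Q|=o\,m\,[Q_k:(1-w)Q].$$
Also $[(1-w)P:(1-w)Q]=[P:Q+\mathbb Z\omega_k]=|P/Q|/o$. Hence $m\,[Q_k:(1-w)P]=1$, as claimed.

Let $R'$ be a component of $R_k$, with lattices $Q'\subset P'$. Let $w'$ and $x_0'$ be the corresponding components of $w$ and $x_0$, and let $\varpi$ be the fundamental weight of $R'$ at the vertex adjacent to $k$. Since $\beta\in\alpha_k+Q_k$, the claim and (10) give
$$\det(1-w')=|P'/Q'|,\qquad(1-w')x_0'\equiv-\varpi\pmod{Q'}.\tag{13}$$

**Step 4: bounding $\Theta'=\sum_{\alpha\in R_0\cap R'}\theta_\alpha$.**

Suppose $R'=A_{p-1}$ and $\varpi=\varpi_j$. Then $w'$ is a $p$-cycle, and every $\theta_\alpha$ equals $1/p$. By (13), consecutive coordinates of $x_0'$ along the cycle differ by $j/p$ modulo $\mathbb Z$. So $|R_0\cap R'|=p(\gcd(j,p)-1)$, and
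$$\Theta'=\gcd(j,p)-1.$$
In particular, a chain attached to $k$ at one end contributes nothing.

Otherwise $R'$ is $D_5,D_6,D_7,E_6$ or $E_7$, and $\varpi$ is minuscule. By (13), $x_0'\notin P'$, so $R_0\cap R'$ is a proper subsystem. It therefore has at most $24,40,60,40,72$ roots respectively. All but a few roots have $\theta_\alpha\le\frac16$:

- In type $D$, $\det(1-w')=4$ means that $w'$ consists of two negative cycles. A root involving a coordinate in a cycle of length $p$ has $\theta_\alpha\le1/(2p)$, and one cycle has length at least $3$. The only possible exceptions are the four roots inside a cycle of length $2$, which have $\theta_\alpha=\frac14$.
- In type $E$, Galois conjugation shows that $\theta_\alpha=1/h$, where $h$ is the largest order of an eigenvalue of $w'$ occurring in $\alpha$. The $h$-th cyclotomic polynomial, $h>1$, takes the value $p$ at $1$ if $h$ is a power of a prime $p$, and the value $1$ otherwise.
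  - For $E_6$ the determinant is $3$, so the only possible factor with $h<6$ is a single one with $h=3$. At most six roots lie in its plane.
  - For $E_7$ the determinant is $2$ and the rank is odd, so the only such factor is a single one with $h=2$. At most two roots lie on its line.

Thus $\Theta'$ exceeds $\frac16|R_0\cap R'|$ by at most $\frac13$ in type $D$, at most $1$ for $E_6$, and at most $\frac23$ for $E_7$.

For $k\ne4$, only the component $R'$ containing the vertex $4$ can contribute. The results are as follows.

| $k$ | $R'$ | upper bound for $\Theta'$ | $\iota_k-l-1$ |
|---|---|---|---|
| 1 | $D_5,\ D_6,\ D_7$ | $13/3,\ 7,\ 31/3$ | $5,\ 9,\ 14$ |
| 2 | $A_{l-1}$, $j=3$ | $2$ | at least $4$ |
| 3 | $A_{l-2}$, $j=2$ | $1$ | at least $2$ |
| 5 | $A_4$, $j=2$ | $0$ | $2$ |
| 6 | $D_5$ | $13/3$ | $5$ |
| 7 | $E_6$ | $23/3$ | $10$ |
| 8 | $E_7$ | $38/3$ | $20$ |

Every row contradicts (11). So $k=4$. Then (11) gives $R_0=\emptyset$, and Lemma 6 identifies the structure with $M_{DZ}(R,4)$.

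The original structure is its pull-back under $x\mapsto Nx$. It belongs only to the vertex $4$. It has $\kappa=\kappa_4/N^2$, which is smaller than $\kappa_k$ for every $k\ne4$. ∎
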